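\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\de}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\OP}{O_{\mathbb P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Spontaneous Synchronization in Spatially Structured Networks of Neural Oscillators with Disorder and Delay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study finite networks of phase oscillators with random frequencies, several populations and distributed delays. For Gaussian frequencies, and for analytic Gaussian scale mixtures, Kuramoto's synchronization scenario is proven at every supercritical coupling. A network started from independent uniform phases synchronizes at time $(2\lambda)^{-1}\log N+O(1)$. Its order parameter rises to the value predicted by Kuramoto and stays there up to times $o(N/\log^2N)$. The proof rests on a comparison principle for the mean-field equation, which we derive from complete monotonicity. For the classical model with any bounded even unimodal frequency density, we show that Kuramoto's value asymptotically bounds the time-averaged order parameter for all initial phases and arbitrarily long times. With jump diffusion noise, we show that the linear stability threshold of the McKean-Vlasov equation is its threshold of global stability.
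\end{abstract}

\section{Introduction and main results}

The aim of this paper is to prove that a large but finite network of heterogeneous neural oscillators synchronizes by itself, and to determine when it does so and to what degree. Mehri, Scheutzow, Stannat and Zangeneh \cite{MSSZ} proved propagation of chaos on bounded time intervals for a general class of networks with spatial structure, delay and disorder. A main reason for taking such limits is to explain collective rhythms. The birth of a rhythm, however, cannot be seen on bounded time intervals. If the initial phases are independent and uniform, the McKean-Vlasov limit remains incoherent forever, however strong the coupling. One has to follow the finite network for times that diverge with its size, and one has to control the mean-field dynamics far from equilibrium.

We treat this problem for the standard phase description of neural oscillators. There are $P$ populations $\Gamma_1,\dots,\Gamma_P$ of $N$ neurons each. Neuron $j\in\Gamma_\alpha$ has a random frequency $\omega_j$ with density $g_\alpha$, and its phase satisfies
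\begin{equation}\label{network}
\dot\theta_j(t)=\omega_j+\sum_{\beta=1}^P\frac1N\sum_{k\in\Gamma_\beta}\int_{[0,\tau\wedge t]}\sin\big(\theta_k(t-u)-\theta_j(t)\big)\,J_{\alpha\beta}(\de u),\qquad t\ge0 .
\end{equation}
The measure $J_{\alpha\beta}$ describes the strength and the delays of the transmission from $\Gamma_\beta$ to $\Gamma_\alpha$. Phases are measured in a frame rotating at the central frequency, and the coupling is assumed to have no phase lag in this frame. The order parameters are
\[
z_\alpha(t):=\frac1N\sum_{j\in\Gamma_\alpha}e^{i\theta_j(t)}\quad(t\ge0),\qquad z_\alpha(t):=0\quad(t<0).
\]
With $q:=\frac12J*z$, each neuron in $\Gamma_\alpha$ obeys
\begin{equation}\label{driven}
\dot\theta=\omega+2\Im\big(q_\alpha(t)e^{-i\theta}\big).
\end{equation}
Let $\bar J$ be the matrix of total masses of $J$. Kuramoto's self-consistency argument \cite{K} predicts that $|z_\alpha|$ settles at a value $r_\alpha$ with
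\begin{equation}\label{selfcons}
r_\alpha=\Phi_\alpha(m_\alpha),\qquad m=\tfrac12\bar Jr,\qquad \Phi_\alpha(m):=2m\int_{-1}^1\sqrt{1-x^2}\,g_\alpha(2mx)\,\de x .
\end{equation}
The value should be positive when
\[
\Lambda:=\text{spectral radius of }\Big(\frac\pi2\bar J_{\alpha\beta}\,g_\beta(0)\Big)_{\alpha,\beta}
\]
exceeds one. Kopell asked for a rigorous version of this prediction. In the formulation recorded by Strogatz \cite{S}, for large $N$, most initial phases and most frequencies, the order parameter should approach Kuramoto's value and remain within $O(N^{-1/2})$ of it for a large fraction of the time.

Most of the rigorous work concerns one population without delay and with $N=\infty$. The linear stability of incoherence was analyzed in \cite{SM} and its local nonlinear stability in \cite{C,D,FGG}. Chiba \cite{C} and Dietert \cite{D} described the bifurcation for couplings close to the critical one. Dietert also proved global stability of incoherence below an energy threshold, which is sharp if the Fourier transform of $g$ is nonnegative. Local stability of the partially locked states is treated in \cite{MS,DFG}. For Lorentzian frequencies the mean-field dynamics reduces to an explicit ordinary differential equation \cite{OA1,OA2}. For bounded frequencies and large coupling, complete locking is proven in \cite{HR,MP}. We refer to \cite{DF} for a survey.

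For Gaussian frequencies and a general supercritical coupling, we are not aware of a proof that the dynamics leads from incoherence to Kuramoto's state, even for $N=\infty$. For finite $N$, the usual Gronwall argument controls only times of order $\log N$. We overcome the first difficulty by a comparison principle (Theorem \ref{thm:mf}) and the second by a law of large numbers that is uniform over all inputs (Lemma \ref{lem:closure}). Our main result is Theorem \ref{thm:main}. The assumptions are as follows.

\begin{hyp}\label{hyp}
\leavevmode
\begin{itemize}
\item Assumption on the synaptic transmission
\begin{enumerate}[label=(H\arabic*)]
\item The $J_{\alpha\beta}$ are finite nonnegative measures on $[0,\tau]$, and $\bar J$ is nonzero and irreducible.
\end{enumerate}
\item Assumption on the disorder
\begin{enumerate}[label=(H\arabic*),start=2]
\item $g_\alpha(\omega)=\int_{(0,\infty)}e^{-s\omega^2}\mu_\alpha(\de s)$ for a nonnegative measure $\mu_\alpha$. For some $\eta>0$, $g_\alpha$ is analytic on $\{|\Im\omega|\le\eta\}$, and $|g_\alpha(\omega)|\le C/(1+|\omega|^2)$ there.
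\end{enumerate}
\item Assumption on the initial condition
\begin{enumerate}[label=(H\arabic*),start=3]
\item All $\omega_j$ and $\theta_j(0)$ are independent, and $\theta_j(0)$ is uniform on $[0,2\pi)$.
\end{enumerate}
\end{itemize}
\end{hyp}

\begin{example}[Kuramoto model]
Gaussian and Lorentzian densities, and Student densities with at least one degree of freedom, satisfy (H2). The classical model is $P=1$, $J=K\delta_0$. Then $\Lambda=K/K_c$ with $K_c=2/(\pi g(0))$, and \eqref{selfcons} reads $r=\Phi(Kr/2)$. We write $r_\infty(K)$ for the largest solution of this equation.
\end{example}

\subsection{The mean-field equation}

Put $Q:=\frac12\max_\alpha\sum_\beta\bar J_{\alpha\beta}$. An \emph{input} is a measurable function $q:\R\to\mathbb C$ with $|q|\le Q$. The components of $\frac12J*z$ are inputs. If $\theta$ solves \eqref{driven} with input $q$, then $e^{i\theta}$ solves the Riccati equation
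\begin{equation}\label{riccati}
\dot a=i\omega a+q-\bar q\,a^2 .
\end{equation}
Its solutions are $a=B/A$, where
\begin{equation}\label{linear}
\dot A=\bar qB,\qquad \dot B=i\omega B+qA ,
\end{equation}
so that its flow consists of M\"obius maps \cite{MMS}. Following Ott and Antonsen \cite{OA1,OA2}, we also let $\omega$ range over the upper half-plane $\Hh$. With $y=\Im\omega\ge0$,
\begin{equation}\label{modulus}
\frac{\de}{\de t}|a|^2=-2y|a|^2+2\Re(\bar qa)\,(1-|a|^2).
\end{equation}
Hence the unit disc is invariant, and for $y>0$ so is a smaller closed disc around $0$ that depends only on $y$ and $Q$. For solutions in the smaller disc, \eqref{modulus} bounds the derivative of the flow:
\begin{equation}\label{contraction}
\Big|\exp\int_s^t(i\omega-2\bar qa)\Big|\le e^{-y(t-s)}\frac{1-|a(t)|^2}{1-|a(s)|^2}\le C_y\,e^{-y(t-s)} .
\end{equation}
The solution started from $0$ at time $s$ therefore converges as $s\to-\infty$. The limit $a[q](t,\omega)$ is analytic in $\omega\in\Hh$ and has modulus less than one.

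A bounded analytic function $F$ on $\Hh$ is identified with its boundary values. By (H2),
\[
\langle F\rangle_\alpha:=\int_\R F(\omega)g_\alpha(\omega)\,\de\omega=\int_\R F(\omega+i\eta)\,g_\alpha(\omega+i\eta)\,\de\omega .
\]
We define the response of population $\alpha$ by $R_\alpha[q](t):=\langle a[q](t,\cdot)\rangle_\alpha$. It commutes with time shifts and with multiplication by $e^{i\varphi}$. If $q$ vanishes for $t<0$, the mean value property of M\"obius maps gives
\begin{equation}\label{meanvalue}
R_\alpha[q](t)=\E\,e^{i\theta(t)},\qquad t\ge0,
\end{equation}
where $\theta$ solves \eqref{driven} with this input and with $(\theta(0),\omega)$ distributed as in (H3). The mean-field equation for a vector of inputs is
\begin{equation}\label{mf}
q=\T[q],\qquad \T[q]_\alpha:=\frac12\sum_{\beta}J_{\alpha\beta}*R_\beta[q_\beta].
\end{equation}

All convolution kernels below vanish on $(-\infty,0)$. In particular $\hat g_\alpha(u):=\langle e^{i\omega u}\rangle_\alpha$ for $u\ge0$. For $0<c\le\eta/4$ we use the norms $\|x\|_t:=\sup_{u\ge0}e^{-cu}|x(t-u)|$. For a constant input $m\in[0,Q]$ and $\zeta:=-i\omega$, the function $a[m]$ equals
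\[
a_m=\frac{2m}{\zeta+\kappa},\qquad\text{where}\quad\kappa:=\sqrt{\zeta^2+4m^2}=\zeta+2ma_m .
\]
On the real line $\Re a_m=(1-\omega^2/4m^2)_+^{1/2}$ and $\Im a_m$ is odd. Thus $R_\alpha[m]=\Phi_\alpha(m)$. We drop the index $\alpha$ in the next lemma.

\begin{lem}\label{lem:response}
Let $q$, $\tilde q$ and $m+x$ be inputs, with $m\in(0,Q]$ constant.
\begin{enumerate}[label=(\alph*)]
\item The functions $R[q]$ are bounded by one and equicontinuous, and
\[
|R[q](t)-R[\tilde q](t)|\le C\int_0^\infty e^{-\eta u}|q-\tilde q|(t-u)\,\de u .
\]
\item The remainder $\mathcal N[q]:=R[q]-\hat g*q$ satisfies
\[
|\mathcal N[q](t)-\mathcal N[\tilde q](t)|\le C(\|q\|_t+\|\tilde q\|_t)^2\,\|q-\tilde q\|_t .
\]
\item Let $k^{\pm}(u):=\langle(1\pm a_m^2)e^{-\kappa u}\rangle$. Then
\[
R[m+x](t)=\Phi(m)+(k^-*\Re x)(t)+i\,(k^+*\Im x)(t)+O(\|x\|_t^2).
\]
The kernels $k^\pm$ are real and $O(e^{-\eta u})$, with $\int k^-=\Phi'(m)$ and $\int k^+=\Phi(m)/m$.
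\end{enumerate}
\end{lem}

\begin{proof}
Equicontinuity follows from $|a|\le1$ and $|\dot a|\le|\omega|+2Q$. For the other estimates take $\Im\omega=\eta$. The derivative of $a=a[q]$ in the direction $x$ is
\begin{equation}\label{derivative}
\int_{-\infty}^t(x-\bar xa^2)(s)\,\exp\Big(\int_s^t(i\omega-2\bar qa)\Big)\de s .
\end{equation}
By \eqref{contraction}, the bound in (a) holds for $a[q]-a[\tilde q]$, uniformly in $\Re\omega$. This proves (a). Since $a(t)=\int_{-\infty}^te^{i\omega(t-s)}(q-\bar qa^2)(s)\,\de s$ and $\|x\|_{t-u}\le e^{cu}\|x\|_t$, it also proves (b).

For (c), the difference $\delta=a[m+x]-a_m$ satisfies $|\delta(t)|\le C\|x\|_t$ and
\[
\dot\delta=-\kappa\delta+x-\bar xa_m^2+O(|\delta|^2+|x||\delta|),\qquad\Re\kappa\ge\eta .
\]
Variation of constants gives the expansion. The kernels are real because $g$ is even. Their integrals follow from $(1-a_m^2)/\kappa=\partial_ma_m$ and $(1+a_m^2)/\kappa=a_m/m$.
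\end{proof}

The linearization of $\T$ at $0$ is convolution with $L_{\alpha\beta}:=\frac12J_{\alpha\beta}*\hat g_\beta$. By (H2), $0\le L(u)\le Ce^{-\eta u}$. The spectral radius of the Laplace transform $\widehat L(p)$ decreases strictly from $\Lambda$ to $0$ on $[0,\infty)$. If $\Lambda>1$, there is thus a unique $\lambda>0$ such that $\widehat L(\lambda)v=v$ for a strictly positive vector $v$, which we fix.

\begin{thm}\label{thm:mf}
Assume (H1) and (H2).
\begin{enumerate}[label=(\roman*)]
\item If $q\le\tilde q$ are real inputs, then $R_\alpha[q]$ and $R_\alpha[\tilde q]$ are real and $R_\alpha[q]\le R_\alpha[\tilde q]$.
\item Let $\Lambda>1$. Then \eqref{selfcons} has a unique strictly positive solution $(r,m)$. Equation \eqref{mf} has a unique solution $q^*$ on $\R$ with $q^*(t)=e^{\lambda t}v+O(e^{2\lambda t})$ as $t\to-\infty$. The profiles $\rho_\alpha:=R_\alpha[q_\alpha^*]$ are real and nondecreasing, with $\rho_\alpha(-\infty)=0$ and $\rho_\alpha(+\infty)=r_\alpha$.
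\end{enumerate}
\end{thm}

The comparison principle (i) is false for oscillators of one fixed frequency $\omega\ne0$. It appears only after averaging over the disorder. Section \ref{sec:mf} contains the proof.

\subsection{Synchronization of the finite network}

Let $U^{q,t}(\theta_0,\omega)$ denote $e^{i\theta(t)}$, where $\theta$ solves \eqref{driven} with input $q$ and $\theta(0)=\theta_0$. Define
\[
\varepsilon_N(T):=\max_\alpha\ \sup_{q}\ \sup_{0\le t\le T}\Big|\frac1N\sum_{j\in\Gamma_\alpha}U^{q,t}(\theta_j(0),\omega_j)-R_\alpha[q](t)\Big| ,
\]
where $q$ runs over all inputs that vanish for $t<0$. This includes the input generated by the network, however it depends on the data. The network therefore satisfies
\begin{equation}\label{closure}
|z_\alpha-R_\alpha[q_\alpha]|\le\varepsilon_N(T),\qquad|q_\alpha-\T[q]_\alpha|\le Q\,\varepsilon_N(T)\qquad\text{on }(-\infty,T].
\end{equation}

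\begin{lem}\label{lem:closure}
Under Hypothesis \ref{hyp}, for all $N\ge2$ and $T>0$,
\[
\E\,\varepsilon_N(T)\le C\sqrt{\frac{T+\log N}{N}}\,\log N .
\]
\end{lem}

\begin{proof}
By \eqref{linear},
\[
U^{q,t}(\theta_0,\omega)=\frac{B_0(\omega)+e^{i\theta_0}B_1(\omega)}{A_0(\omega)+e^{i\theta_0}A_1(\omega)},
\]
where the four coefficients are entire and bounded by $e^{(|\Im\omega|+Q)T}$. For real $\omega$ the denominator equals $\exp\int_0^t\bar qe^{i\theta}$, so its modulus is at least $e^{-QT}$.

On $I_k=[k-\frac12,k+\frac12)$, $k\in\mathbb Z$, replace the coefficients by their Taylor polynomials of degree $d$ at $k$. By Cauchy's estimate the errors are at most $e^{(1+Q)T}2^{-d}$. With $d=\lceil C(T+\log N)\rceil$, this changes $U^{q,t}$ by at most $1/N$. The real and imaginary parts of the approximation are bounded by $2$ and have the form $f_1/f_2$ with $f_2>0$. Here $f_1,f_2$ lie in the span of $\omega^l$, $\omega^l\cos\theta_0$, $\omega^l\sin\theta_0$ with $l\le2d$. The subgraphs $\{(\theta_0,\omega,x):f_1-xf_2>0\}$ are positivity sets of a vector space of dimension $O(d)$. They therefore form a class of VC dimension $O(d)$.

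For a uniformly bounded class with this property and $n$ i.i.d.\ points $X_i$,
\[
\E\sup_f\Big|\sum_{i\le n}\big(f(X_i)-\E f(X_i)\big)\Big|\le C\sqrt{dn};
\]
see \cite[Theorems 2.6.7 and 2.14.1]{VW}. Let $N_k$ be the number of frequencies of $\Gamma_\alpha$ in $I_k$, and let $p_k=\int_{I_k}g_\alpha\le C/(1+k^2)$. Apply the bound conditionally on which frequencies fall in $I_k$, and use $\E|N_k-Np_k|\le\sqrt{Np_k}$. The contribution of $I_k$ to $N\E\varepsilon_N(T)$ is then at most $C\sqrt{dNp_k}$. Sum this over $|k|\le N$. The remaining intervals and the approximation errors contribute $O(1)$.
\end{proof}

We write $X_N=\OP(e_N)$ if the sequence $X_N/e_N$ is tight.

\begin{thm}\label{thm:main}
Assume Hypothesis \ref{hyp}. Let $T_N\ge\log N$ be such that
\[
e_N:=\sqrt{T_N/N}\,\log N\to0 .
\]
\begin{enumerate}[label=(\roman*)]
\item If $\Lambda<1$, then $\sup_{t\le T_N}|z(t)|=\OP(e_N)$.
\item If $\Lambda>1$, there are random times $t_N$ such that $2\lambda t_N-\log N$ converges in law to a shifted Gumbel variable, and
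\begin{equation}\label{profile}
\max_\alpha\sup_{0\le t\le T_N}\big|\,|z_\alpha(t)|-\rho_\alpha(t-t_N)\big|\to0\qquad\text{in probability.}
\end{equation}
Moreover, for a constant $C_0$,
\begin{equation}\label{rate}
\sup_{C_0\log N\le t\le T_N}\ \min_{\varphi\in\R}|z(t)-e^{i\varphi}r|=\OP(e_N).
\end{equation}
\end{enumerate}
\end{thm}

Thus all populations lock to a common phase, with Kuramoto's amplitudes. They remain locked up to any time $o(N/\log^2N)$, and the error is $N^{-1/2+o(1)}$ up to times $N^{o(1)}$. The theorem is proven in Section \ref{sec:main}.

\subsection{Arbitrary times, arbitrary initial phases and noise}

In this subsection $P=1$, $J=K\delta_0$ with $K>0$, and $g$ is any bounded even density that is nonincreasing on $[0,\infty)$. Neither (H2) nor (H3) is assumed. The first result has no upper restriction on the time horizon.

\begin{thm}\label{thm:alltimes}
Let $\omega_1,\omega_2,\dots$ be i.i.d.\ with density $g$. Almost surely the following holds.
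\begin{enumerate}[label=(\roman*)]
\item If $K<2/(\pi\|g\|_\infty)$, then for all large $N$, all initial phases and all $T>0$,
\[
\frac1T\int_0^T|z(t)|^2\,\de t\le C\Big(\frac1T+\frac{\log N}{N}\Big),\qquad C=C(K,g).
\]
\item For all $K,\delta>0$ there are $N_0,T_0$ such that, for $N\ge N_0$, $T\ge T_0$ and all initial phases,
\[
\frac1T\int_0^T|z(t)|^2\,\de t\le r_\infty(K)^2+\delta .
\]
\end{enumerate}
\end{thm}

Now let $Z$ be a symmetric L\'evy process with $\E e^{inZ_t}=e^{-t\Psi(n)}$, and suppose that $\Psi(n)\ge D:=\Psi(1)>0$ for all integers $n\ge1$. Brownian motions, symmetric stable processes, compound Poisson processes with centered Gaussian jumps, and their independent sums have this property. Consider the McKean-Vlasov equation
\begin{equation}\label{mkv}
\de\theta_t=\big(\omega+K\Im(z(t)e^{-i\theta_t})\big)\de t+\de Z_t,\qquad z(t)=\E\,e^{i\theta_t}.
\end{equation}
Here $(\theta_0,\omega)$ is independent of $Z$, and $\omega$ has density $g$. Put
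\[
K_c(D):=2\Big(\int\frac{D}{D^2+\omega^2}\,g(\omega)\,\de\omega\Big)^{-1}.
\]
For $K>K_c(D)$ incoherence is linearly unstable, since the characteristic equation $K=K_c(D+p)$ of \cite{SM} has a root $p>0$.

\begin{thm}\label{thm:noise}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $K<K_c(D)$, then for every joint law of $(\theta_0,\omega)$ we have $z(t)\to0$ and
\[
\int_0^\infty|z(t)|^2\,\de t\le\frac{\log4}{K(1-K/K_c(D))}.
\]
The same holds for $Z=0$, with $2/(\pi\|g\|_\infty)$ in place of $K_c(D)$.
\item If $Z$ is a Brownian motion and $K>K_c(D)$, then \eqref{mkv}, read modulo $2\pi$, has exactly one stationary solution with $z\ne0$, up to rotation.
\end{enumerate}
\end{thm}

Part (ii) answers the uniqueness question for unimodal disorder discussed in \cite{L}; the case of small disorder is treated in \cite{GLP}. Both theorems are proven in Section \ref{sec:bounds}.

\begin{remark}
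Theorem \ref{thm:main} answers Kopell's question on the stated time scales and with the stated loss in the rate. Below the threshold, Theorem \ref{thm:alltimes} answers it for arbitrarily long times, up to a logarithm. Above the threshold we do not prove a lower bound on $|z|$ for times of order $N$ or longer. Nor do we prove convergence there for all unimodal densities, for arbitrary initial laws, or in the presence of noise.
\end{remark}

\section{Proof of Theorem \ref{thm:mf}}\label{sec:mf}

We use the variable $\zeta=-i\omega$, which ranges over the right half-plane. Let $\mathcal C$ be the convex cone of analytic functions of $\zeta$ that have nonnegative real part and are real on $(0,\infty)$.

We need three standard facts \cite{SSV}. A function on $(0,\infty)$ is completely monotone if and only if it is the Laplace transform of a nonnegative measure. Products of such functions are completely monotone. If $b$ is a Bernstein function, that is, $b\ge0$ and $b'$ is completely monotone, then $e^{-b}$ is completely monotone.

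\begin{lem}\label{lem:positive}
Let $h,n\in\mathcal C$, and suppose that $h$ and $F(\zeta):=h(\zeta)e^{-\zeta n(\zeta)}$ are bounded. Then $\langle F\rangle_\alpha\ge0$.
\end{lem}

\begin{proof}
For $p>0$, Poisson's formula gives
\begin{equation}\label{laplace}
\frac{F(\sqrt p)}{\sqrt p}=\frac1\pi\int_\R\frac{\Re F(-i\omega)}{p+\omega^2}\,\de\omega=\frac1\pi\int_0^\infty e^{-ps}\Big[\int_\R\Re F(-i\omega)\,e^{-s\omega^2}\de\omega\Big]\de s .
\end{equation}
The same formula for $h$ shows that $h(\sqrt p)/\sqrt p$ is completely monotone. The Herglotz representation of the nonnegative harmonic function $\Re n$ gives
\[
\sqrt p\;n(\sqrt p)=\gamma p+\int_\R\frac{p}{p+\omega^2}\,\nu(\de\omega)
\]
with $\gamma\ge0$ and $\nu\ge0$. This is a Bernstein function of $p$. Hence $F(\sqrt p)/\sqrt p$ is a product of two completely monotone functions.

The bracket in \eqref{laplace} is continuous in $s>0$, so by uniqueness of Laplace transforms it is nonnegative. Integrate it against $\mu_\alpha(\de s)$, and note that $\Im F(-i\omega)$ is odd in $\omega$.
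\end{proof}

\paragraph{Proof of (i):} Let $q$ be real. Then $a=a[q]$ is real for real $\zeta$, so $R_\alpha[q]$ is real. By \eqref{derivative}, the derivative of $R_\alpha[q](t)$ in a real direction $x$ is $\int_{-\infty}^t\langle F_{t,s}\rangle_\alpha\,x(s)\,\de s$, where
\[
F_{t,s}=(1-a(s)^2)\exp\Big(-\int_s^t(\zeta+2qa)\Big),\qquad|F_{t,s}|\le2e^{2Q(t-s)} .
\]
Since $\dot a=-\zeta a+q(1-a^2)$, we have
\[
\frac{\de}{\de t}\log(1-a^2)=\frac{2\zeta a^2}{1-a^2}-2qa .
\]
Consequently
\begin{equation}\label{key}
F_{t,s}=(1-a(t)^2)\exp\Big(-\zeta\int_s^t\frac{1+a^2}{1-a^2}\Big).
\end{equation}
As $|a|<1$, both $1-a^2$ and $(1+a^2)/(1-a^2)$ belong to $\mathcal C$. Lemma \ref{lem:positive} gives $\langle F_{t,s}\rangle_\alpha\ge0$. Integration along the segment from $q$ to $\tilde q$ proves (i).

Since $\kappa=\zeta(1+a_m^2)/(1-a_m^2)$ and $1\pm a_m^2\in\mathcal C$, the same lemma shows that the kernels in Lemma \ref{lem:response}(c) satisfy
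\begin{equation}\label{kpos}
k^+\ge0,\qquad k^-\ge0 .
\end{equation}

\paragraph{Proof of (ii):} By (H2), $g_\alpha'<0$ on $(0,\infty)$. Hence $\Phi_\alpha(m)/m$ has a strictly negative derivative, that is,
\begin{equation}\label{sublinear}
m\,\Phi_\alpha'(m)<\Phi_\alpha(m),\qquad m>0 .
\end{equation}
Let $m,m'$ be strictly positive solutions of $m=\frac12\bar J\Phi(m)$, and put $\sigma=\max_\alpha m_\alpha/m'_\alpha$. If $\sigma>1$, then $m\le\frac12\bar J\Phi(\sigma m')<\sigma m'$ in every coordinate, which is impossible. By symmetry, there is at most one strictly positive solution.

Fix $M\ge1$. On $(-\infty,t_0]$ consider the ball of radius $M$ around $e^{\lambda t}v$ in the norm
\[
\sup_{t\le t_0}\max_\alpha e^{-2\lambda t}|x_\alpha(t)|/v_\alpha .
\]
We have $\T[q]=L*q+\frac12J*\mathcal N[q]$. Convolution with $L$ fixes $e^{\lambda t}v$. It has norm less than one, because $\widehat L(2\lambda)v<v$. By Lemma \ref{lem:response}(b), the size and the Lipschitz constant of the second term on the ball tend to zero as $t_0\to-\infty$. For all sufficiently negative $t_0$, the map $\T$ is therefore a contraction of the ball.

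By Lemma \ref{lem:response}(a), \eqref{mf} is a Volterra equation with a Lipschitz right hand side. The fixed point thus extends uniquely to a solution on $\R$, by Picard iteration. Since $M$ is arbitrary, this proves existence and uniqueness of $q^*$.

Start the first iteration at $e^{\lambda t}v$. Start the second at the fixed point on $(-\infty,t_0]$, extended by a constant. By (i) and shift invariance, $\T$ preserves the class of real, nonnegative, nondecreasing functions. So $q^*$ and $\rho$ belong to this class.

The limit $q^*(+\infty)$ exists and is strictly positive. By Lemma \ref{lem:response}(a) it solves $m=\frac12\bar J\Phi(m)$, and $\rho(+\infty)=\Phi(m)=r$, while $\rho(-\infty)=0$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $q=\frac12J*z$ be the input generated by the network. Lemma \ref{lem:closure} gives $\varepsilon_N(T_N)=\OP(e_N)$.

\paragraph{Proof of (i):} Let $v'$ be a strictly positive vector with $\widehat L(0)v'=\Lambda v'$. The function $S(t)=\sup_{s\le t}\max_\alpha|\T[q]_\alpha(s)|/v'_\alpha$ is continuous and vanishes at $0$. By \eqref{closure} and Lemma \ref{lem:response}(b),
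\[
S\le\Lambda S+CS^3+C\varepsilon_N(T_N)\qquad\text{on }[0,T_N].
\]
If $\varepsilon_N(T_N)$ is small, continuity forces $S(T_N)\le C\varepsilon_N(T_N)$. By \eqref{closure} and Lemma \ref{lem:response}(a), the same bound holds for $q$ and $z$.

\paragraph{Proof of (ii):} We follow the network as it leaves incoherence, as it travels along $q^*$, and as it stays near the circle $\{e^{i\varphi}m\}$. The constant $c\le\min(\eta,\lambda)/4$ is chosen small enough for the three applications of Lemma \ref{lem:renewal} below.

\paragraph{Step 1: Escape from incoherence.} Put $T=\log^2N$ and $\beta_N=N^{-1/2}\log^3N$. Let
\[
z^0_\alpha(t)=\mathbf 1_{\{t\ge0\}}\frac1N\sum_{j\in\Gamma_\alpha}e^{i\theta_j(0)+i\omega_jt},\qquad h=\tfrac12J*z^0 ,
\]
and
\[
\delta_N=\max_\alpha\int_0^{2T}\Big(\Big|\frac1N\sum_{j\in\Gamma_\alpha}e^{i\omega_ju}-\hat g_\alpha(u)\Big|+\Big|\frac1N\sum_{j\in\Gamma_\alpha}e^{2i\theta_j(0)+i\omega_ju}\Big|\Big)\de u .
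\]
Both averages are centered, so $\E\delta_N\le CT/\sqrt N$. By \eqref{riccati},
\[
e^{i\theta_j(t)}=e^{i\theta_j(0)+i\omega_jt}+\int_0^te^{i\omega_j(t-s)}\big(q_\alpha-\bar q_\alpha e^{2i\theta_j}\big)(s)\,\de s .
\]
In particular, $e^{2i\theta_j(s)}$ differs from $e^{2i\theta_j(0)+2i\omega_js}$ by at most $4\int_0^s|q_\alpha|$. Average over $j$ and convolve with $\frac12J$. This gives, on $[0,T]$,
\begin{equation}\label{expansion}
q=h+L*q+E,\qquad|E(t)|\le C\delta_N\sup_{s\le t}|q(s)|+C\Big(\int_0^t|q|\Big)^2 .
\end{equation}

Apply Lemma \ref{lem:renewal} to $e^{-\lambda u}L(u)$. The resolvent of $L$ is then $G(u)=e^{\lambda u}v\ell^{\top}+O(e^{(\lambda-c)u})$, with a strictly positive vector $\ell$. Define
\[
\xi_N:=\int_0^\infty e^{-\lambda s}\ell^\top h(s)\,\de s=\sum_\beta\frac{b_\beta}N\sum_{j\in\Gamma_\beta}\frac{e^{i\theta_j(0)}}{\lambda-i\omega_j},\qquad b_\beta=\frac12\sum_\alpha\ell_\alpha\int e^{-\lambda u}J_{\alpha\beta}(\de u)>0 .
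\]
By the central limit theorem, $\sqrt N\xi_N$ converges in law to a nondegenerate rotation invariant complex Gaussian variable. Set
\[
t_N:=-\lambda^{-1}\log|\xi_N|,\qquad\varphi_N:=\arg\xi_N .
\]
Then $2\lambda t_N-\log N=-\log(N|\xi_N|^2)$. This converges in law to minus the logarithm of an exponential variable, which is a shifted Gumbel variable.

From now on we work on the event
\[
\mathcal G_N=\big\{\varepsilon_N(T)\le\beta_N,\quad\delta_N\le\beta_N,\quad N^{-1/2}/\log N\le|\xi_N|\le\beta_N\big\},
\]
whose probability tends to one. All $o(1)$ terms are uniform on $\mathcal G_N$. On this event $t_N\to\infty$ and $t_N\le\lambda^{-1}\log N\le T/2$ for large $N$. Taking the zero input in the definition of $\varepsilon_N$ shows that $|h|\le C\beta_N$ on $[0,T]$, and $h$ is bounded everywhere. Hence $q^{\rm lin}:=h+G*h$ satisfies
\begin{equation}\label{qlin}
|q^{\rm lin}(t)-\xi_Ne^{\lambda t}v|\le C\beta_Ne^{(\lambda-c)t},\qquad0\le t\le t_N .
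\end{equation}
Moreover, $\beta_Ne^{(\lambda-c)t_N}=\beta_N|\xi_N|^{-1+c/\lambda}=o(1)$.

Put $X(t)=|\xi_N|e^{\lambda t}+\beta_Ne^{(\lambda-c)t}$. Suppose that $|q-q^{\rm lin}|\le X$ on $[0,t]$ for some $t\le t_N$. Then $|q|\le CX$ and $|E|\le C(\delta_NX+X^2)$ on $[0,t]$. We have $q-q^{\rm lin}=E+G*E$. For $s\le t$ we also have $X(s)\le2\beta_Ne^{\lambda s}$ and $X(s)\le X(t)e^{-3\lambda(t-s)/4}$. It follows that
\begin{equation}\label{bootstrap}
|q-q^{\rm lin}|(t)\le C\beta_N^2Te^{\lambda t}+CX(t)^2\le o(1)X(t)+CX(t)^2 .
\end{equation}
If $S_0$ is a large constant and $N$ is large, the right hand side is at most $X(t)/2$ for $t\le t_N-S_0$. The function $q-q^{\rm lin}$ is continuous and vanishes at $0$. Therefore \eqref{bootstrap} holds on all of $[0,t_N-S_0]$.

Let $q^N(t):=e^{-i\varphi_N}q(t_N+t)$. Combining \eqref{qlin} and \eqref{bootstrap}, and recalling that $q$ vanishes at negative times, we obtain
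\begin{equation}\label{escape}
|q^N(t)-e^{\lambda t}v|\le Ce^{2\lambda t}+o(1)\qquad\text{uniformly in }t\le-S_0 .
\end{equation}

\paragraph{Step 2: The transition.} Choose any sequence of realizations in $\mathcal G_N$. By \eqref{closure}, $q^N=\T[q^N]+o(1)$ on $(-\infty,T/2]$. The functions $\T[q^N]$ are bounded and equicontinuous. So every subsequence of $(q^N)$ has a further subsequence that converges locally uniformly.

The limit solves \eqref{mf} by Lemma \ref{lem:response}(a). By \eqref{escape} and Theorem \ref{thm:mf}, it equals $q^*$. Using \eqref{escape} once more for very negative times, we get for every $S$
\begin{equation}\label{transition}
\sup_{t\le S}|q^N(t)-q^*(t)|=o(1),\qquad\sup_{t\le S}|e^{-i\varphi_N}z(t_N+t)-\rho(t)|=o(1).
\end{equation}

\paragraph{Step 3: Persistence.} Let $d(t):=\min_\varphi\|q-e^{i\varphi}m\|_t$. We claim that there are $\delta_0,c_0,C>0$ with the following property. If $d(t_0)\le\delta_0$ and $|q-\T[q]|\le\varepsilon\le\delta_0$ on $[t_0,t_1]$, then
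\begin{equation}\label{persistence}
d(t)\le C\big(e^{-c_0(t-t_0)}d(t_0)+\varepsilon\big),\qquad t_0\le t\le t_1 .
\end{equation}

Set $L^\pm_{\alpha\beta}=\frac12J_{\alpha\beta}*k_\beta^\pm$, where $k^\pm_\beta$ is taken at $m_\beta$. These kernels are nonnegative by \eqref{kpos}. Their integrals are irreducible matrices. By \eqref{selfcons} and \eqref{sublinear},
\[
\widehat{L^+}(0)\,m=m,\qquad\widehat{L^-}(0)\,m<m .
\]
By Lemma \ref{lem:renewal}, their resolvents satisfy
\[
G^+(u)=m\tilde\ell^{\top}+O(e^{-cu}),\qquad G^-(u)=O(e^{-cu})
\]
for some vector $\tilde\ell$.

After a shift and a rotation we may assume that $t_0=0$ and that $x=q-m$ has $\|x\|_0=d(0)=:d_0$. Fix $S>0$. Lemma \ref{lem:response}(a) and Gronwall's inequality give $\|x\|_t\le C_S(d_0+\varepsilon)$ on $[0,S\wedge t_1]$. By Lemma \ref{lem:response}(c), on this interval
\[
x(t)=\int_0^t\big(L^-(u)\Re x(t-u)+iL^+(u)\Im x(t-u)\big)\de u+f(t)+O_S(d_0^2+\varepsilon).
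\]
Here $f(t)$ is the same integral over $u>t$, so that $|f(t)|\le Cd_0e^{-\eta t}$. Solving with the resolvents, we find
\[
x(t)=i\varphi m+O(d_0e^{-ct})+O_S(d_0^2+\varepsilon),\qquad\varphi=\int_0^\infty\tilde\ell^\top\Im f=O(d_0).
\]
The constants in the $O$ terms without subscript do not depend on $S$. Since $e^{i\varphi}=1+i\varphi+O(d_0^2)$, it follows for $S\le t_1$ that
\[
d(S)\le\|q-e^{i\varphi}m\|_S\le Cd_0e^{-cS}+C_S(d_0^2+\varepsilon).
\]
Choose $S$ with $Ce^{-cS}\le1/4$. For small $d_0$ we get $d(S)\le d_0/2+C_S\varepsilon$. If $\delta_0$ is small, this can be iterated over consecutive intervals of length $S$. This proves \eqref{persistence}.

\paragraph{Conclusion.} Let $0<\delta\le\delta_0$. Since $q^*(t)\to m$, \eqref{transition} shows that $d(t_N+S)\le\delta$ on $\mathcal G_N$ if first $S$ and then $N$ are large. Apply \eqref{persistence} on $[t_N+S,T_N]$. Together with \eqref{closure} and Lemma \ref{lem:response}(a), it yields, with probability tending to one,
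\[
\min_\varphi|z(t)-e^{i\varphi}r|\le C\big(\delta e^{-c_0(t-t_N-S)}+\varepsilon_N(T_N)\big),\qquad t_N+S\le t\le T_N .
\]
As $\delta$ is arbitrary and $\rho(+\infty)=r$, this and \eqref{transition} prove \eqref{profile}. With $C_0=\lambda^{-1}+c_0^{-1}$ it proves \eqref{rate}. \qed

\section{Proof of Theorems \ref{thm:alltimes} and \ref{thm:noise}}\label{sec:bounds}

The first lemma bounds the rate at which an input can contract the phase of an oscillator. Its part (a) is the nonlinear Plancherel identity for Dirac systems \cite{Den}.

\begin{lem}\label{lem:work}
Let $q$ be an input vanishing for $t<0$. Put
\[
M=\int_0^T|q|^2\,\de t,\qquad w(\omega)=\int_0^T\bar q(t)\,a[q](t,\omega)\,\de t .
\]
\begin{enumerate}[label=(\alph*)]
\item On $\overline\Hh$ we have $|w|\le\sqrt{TM}$ and $\Re w\ge0$. Moreover, $yw(iy)\to M$ as $y\to\infty$, and $\int_\R\Re w=\pi M$.
\item For every solution $\theta$ of \eqref{driven} with input $q$ and frequency $\omega\in\R$, and every $y\ge0$,
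\[
\int_0^T2\Re(\bar qe^{i\theta})\,\de t\le\log4+yT+2\Re w(\omega+iy).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) The first bound is the Cauchy-Schwarz inequality. For real $\omega$, \eqref{modulus} gives $2\Re w=-\log(1-|a(T)|^2)\ge0$. So $\Re w$ is the Poisson integral of a nonnegative function.

At $\omega=iy$ we have $a(t)=\int_0^te^{-y(t-s)}(q-\bar qa^2)\,\de s$. Hence $|a|\le2Q/y$ and $ya\to q$ in $L^2[0,T]$. Thus $yw(iy)\to M$, and Poisson's formula gives $\int\Re w=\pi M$.

(b) Solve \eqref{linear} with $A(0)=1$ and $B(0)=a_0$, where $|a_0|\le1$. Then $A(T)=A_0+a_0A_1=\exp\int_0^T\bar qa$ never vanishes. So $|A_1|\le|A_0|$, and $|A(T)|\le2|A_0|=2e^{\Re w}$. This is the case $y=0$.

Let $\Theta(\omega)=\omega T+2iw(\omega)$. For real $\omega$, $\Re\Theta$ is the mean of $\theta(T)-\theta(0)$ for a uniform initial phase. By comparison in \eqref{driven}, it is nondecreasing in $\omega$. The derivative $\Theta'$ is bounded on $\overline\Hh$, because $|\partial_\omega a|\le Te^{2QT}$. Hence $\Re\Theta'\ge0$ on $\Hh$. It follows that $\Im\Theta(\omega+iy)=yT+2\Re w(\omega+iy)$ is nondecreasing in $y$.
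\end{proof}

The second lemma is a boundary version of Littlewood's subordination principle.

\begin{lem}\label{lem:rearrange}
Let $f$ be the Poisson extension to $\Hh$ of a continuous, integrable, even function that is nonincreasing on $[0,\infty)$. Let $\phi:\Hh\to\Hh$ be analytic with $\phi(iy)/(iy)\to1$ as $y\to\infty$. Then the boundary values of $f\circ\phi$ satisfy
\[
\int_\R(f\circ\phi)\,g\le\int_\R fg .
\]
\end{lem}

\begin{proof}
Fix $b>0$, and let $V$ be the Poisson extension of $(f-f(b))_+$. Then $f\circ\phi-f(b)\le V\circ\phi$, and $V\circ\phi$ is bounded, nonnegative and harmonic. Poisson's formula, applied to $V\circ\phi$ and to $V$, gives
\[
\int_\R V\circ\phi=\lim_{y\to\infty}\pi y\,V(\phi(iy))=\int_\R(f-f(b))_+ .
\]
Hence $\int_{-b}^bf\circ\phi\le2bf(b)+\int(f-f(b))_+=\int_{-b}^bf$. Finally, $g$ is a mixture of indicator functions of such intervals.
\end{proof}

\paragraph{Proof of Theorem \ref{thm:alltimes}:} Let $g_N$ be the empirical measure of the frequencies, and let $P_y(\omega)=y/(\pi(y^2+\omega^2))$. Apply Lemma \ref{lem:work}(b) to $q=Kz/2$ and average over the neurons. This gives
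\begin{equation}\label{master}
\frac{4M}K\le\log4+yT+2\int_\R\Re w\cdot(g_N*P_y),\qquad M=\frac{K^2}4\int_0^T|z|^2 .
\end{equation}

(i) By Lemma \ref{lem:work}(a),
\[
K\Big(1-\frac{\pi K}2\|g_N*P_y\|_\infty\Big)\int_0^T|z|^2\le\log4+yT .
\]
Fix $\delta>0$. Apply Chernoff's bound to the $O(N^2)$ intervals whose endpoints are $N$-quantiles of $g$, and use the Borel-Cantelli lemma. Almost surely, for large $N$, every interval $I$ then satisfies
\[
g_N(I)\le(1+\delta)\|g\|_\infty|I|+C_\delta\frac{\log N}N .
\]
The superlevel sets of $P_y$ are intervals. Therefore
\[
\|g_N*P_y\|_\infty\le(1+\delta)\|g\|_\infty+\frac{C_\delta\log N}{\pi yN} .
\]
Take $\delta$ small, and then $y=C'\log N/N$ with $C'$ large.

(ii) We may assume that $m:=\sqrt{M/T}>0$. The function $W=w/T$ is nonconstant and maps $\Hh$ into the half-disc $\{|W|<m,\ \Re W>0\}$. Hence
\[
\phi:=i\Big(\frac{m^2}W-W\Big)
\]
maps $\Hh$ into $\Hh$, and $\phi(iy)/(iy)\to1$. The number $W/m$ is the root in the unit disc of $i\phi a+m(1-a^2)=0$. This means that $W=m\,a_m\circ\phi$. Lemma \ref{lem:rearrange}, applied to $f=m\Re a_m$ and $\phi(\cdot+iy)$, gives
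\[
\int\Re W\cdot(g*P_y)=\int\Re W(\omega+iy)\,g(\omega)\,\de\omega\le m\,\Phi(m).
\]
Now \eqref{master} and $m\le K/2$ imply
\[
\frac{4m^2}K-2m\Phi(m)\le\frac{\log4}T+y+\frac{\pi K^2}2\|(g_N-g)*P_y\|_\infty .
\]
The left hand side is continuous in $m$ and strictly positive for $m>Kr_\infty(K)/2$. By the Glivenko-Cantelli theorem, the last term almost surely tends to zero for every $y>0$. Choose $y$ small, and then $N_0$ and $T_0$ large. \qed

\paragraph{Proof of Theorem \ref{thm:noise}(i):} Let $q=Kz/2$, and assume $M=\int_0^T|q|^2>0$. For each path of $Z$, the process $\theta-Z$ solves \eqref{driven} with input $qe^{-iZ}$. Apply Lemma \ref{lem:work} to this input with $y=0$, and let $w$ now denote the expectation of the function defined there. Part (a) of the lemma remains true for this $w$, and
\begin{equation}\label{noisemaster}
\frac{4M}K\le\log4+2\int_\R\Re w\cdot g .
\end{equation}
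For $Z=0$ it suffices to bound the integral by $\pi M\|g\|_\infty$.

Let $D>0$. For real $\omega$, let $f_t$ be the density, with respect to the uniform law on the circle, of a noisy oscillator with input $q$, frequency $\omega$ and $f_0=1$. It is a mixture of Poisson kernels whose parameters have modulus at most $\tanh(Qt)$, so it is smooth and positive. If $b(t)$ is the mean of $e^{i\theta}$ under $f_t$, then $w(\omega)=\int_0^T\bar qb$.

Let $\mathcal E$ be the Dirichlet form of $Z$ on the circle, and let $c_n$ be the Fourier coefficients of $\sqrt{f_t}$. The Fokker-Planck equation gives
\[
\frac{\de}{\de t}\int f_t\log f_t=2\Re(\bar qb)-\mathcal E(f_t,\log f_t),
\]
and
\[
\mathcal E(f_t,\log f_t)\ge4\,\mathcal E(\sqrt{f_t},\sqrt{f_t})=4\sum_n\Psi(n)|c_n|^2\ge4D(1-c_0^2).
\]
Since $c_{-n}=\bar c_n$ and $\sum|c_n|^2=1$, the Cauchy-Schwarz inequality yields
\[
|b|^2=4\Big|\sum_{n\ge0}c_{n+1}\bar c_n\Big|^2\le(1+c_0^2)(1-c_0^2)\le2(1-c_0^2).
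\]
The entropy is nonnegative and starts at zero. Therefore
\[
\Re w\ge D\int_0^T|b|^2\ge\frac DM|w|^2\qquad\text{on }\R .
\]
By the maximum principle, $w$ maps $\Hh$ into the open disc with diameter $[0,M/D]$. So $\phi=i(M/w-D)$ satisfies the assumptions of Lemma \ref{lem:rearrange}, and $w=M/(D-i\phi)$. That lemma gives $\int\Re w\cdot g\le2M/K_c(D)$. Insert this in \eqref{noisemaster} and let $T\to\infty$. Since $z$ is uniformly continuous, $z(t)\to0$ follows.

\paragraph{Proof of Theorem \ref{thm:noise}(ii):} Rescale time so that $D=1$. Consider a stationary solution with $z=r>0$, and put $x=Kr$. Given $\omega$, the stationary law is unique, and its moments $a_n=\E[e^{in\theta}\mid\omega]$ satisfy
\[
(n-i\omega)a_n=\frac x2(a_{n-1}-a_{n+1}),\qquad n\ge1 .
\]
The bounded solution is $a_n=I_{n-i\omega}(x)/I_{-i\omega}(x)$, with modified Bessel functions $I_\nu$. The associated continued fraction shows that $a_1$ is bounded and analytic on $\Hh$, with $\Re a_1\ge0$ and $ya_1(iy)\to x/2$. Hence $\int_\R\Re a_1=\pi x/2$.

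For real $\omega$, $\Im a_1$ is odd and $\Re a_1=\frac12\partial_x\log|I_{i\omega}(x)|^2$. The series for a product of Bessel functions \cite[\S5.4]{W} gives $\Re a_1=x\,\psi'(x^2)$, where
\[
\psi=\log Y,\qquad Y(t)=\sum_{k\ge0}b_k\frac{t^k}{k!},\qquad b_k=\prod_{j=1}^k\frac{j-1/2}{j^2+\omega^2},
\]
and primes denote derivatives in $t$. The self-consistency condition is thus
\[
1=K\int\psi'(K^2r^2)\,g\,\de\omega .
\]
The right hand side equals $K/K_c(1)$ at $r=0$, and it is at most $1/r$. It remains to show that $\int\psi''(t)\,g\,\de\omega<0$ for $t>0$.

We have $\int\psi'(t)\,\de\omega=\pi/2$, and $\psi''=O(\omega^{-4})$ locally uniformly in $t$. So $\int\psi''(t)\,\de\omega=0$. We claim that $\partial\psi''/\partial(\omega^2)>0$ at every zero of $\psi''$ with $t>0$. Granting this, $\psi''(t)$ changes sign exactly once for $\omega>0$, from negative to positive, say at $\omega_0$. Then $\int\psi''g=\int\psi''\,(g-g(\omega_0))<0$.

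To prove the claim, let $\psi''(t)=0$ and put $\gamma=\psi'(t)>0$. The ratios $b_{k+1}/b_k$ are unimodal in $k$ and tend to zero. So the Taylor coefficients of $Y'-\gamma Y$ change sign at most twice and are eventually negative. By Descartes' rule of signs, $t$ is a zero of this function of order exactly two, and it is the only positive zero. The function is negative near infinity, and hence $\psi'''(t)<0$.

Let $k$ be random, with probabilities proportional to $b_kt^k/k!$. Put $V(k)=(k-\E k)^2-k$. As $\psi''(t)=0$, the variance of $k$ equals its mean. Differentiating twice then shows that $t^2\partial_t^2\E H(k)=\E[H(k)V(k)]$ for every $H$ of polynomial growth. In particular,
\[
\E V=0,\qquad\E[kV]=t^3\psi'''(t)<0 .
\]
Now $\partial\psi/\partial(\omega^2)=-\E H(k)$ with $H(k)=\sum_{j=1}^k(j^2+\omega^2)^{-1}$. The linear interpolation of $H$ is concave and strictly increasing. Let $H_0$ be the affine function that agrees with it at the two positive roots of $V$. Then $(H-H_0)V\le0$, so $\E[HV]\le\E[H_0V]<0$. This proves the claim. \qed

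\appendix
\section{Renewal equations with nonnegative matrix kernels}

The following form of the renewal theorem is classical; see \cite{Cr} for systems of renewal equations. We include a short proof.

\begin{lem}\label{lem:renewal}
Let $L$ be a $P\times P$ matrix of nonnegative, bounded, exponentially decaying functions on $[0,\infty)$, and let $\widehat L(0)$ be irreducible. Put $G=\sum_{n\ge1}L^{*n}$, so that $x=f+G*f$ is the solution of $x=f+L*x$. For all small $c>0$ the following holds.
\begin{enumerate}[label=(\alph*)]
\item If $\widehat L(0)$ has spectral radius less than one, then $G(u)=O(e^{-cu})$.
\item If $\widehat L(0)v=v$ for a strictly positive vector $v$, then $G(u)=v\ell^\top+O(e^{-cu})$ with a strictly positive vector $\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For small $c$, the matrix $\widehat L(-c)$ still has spectral radius less than one. So $e^{cu}G(u)$ is integrable, and $G=L+L*G$ gives the bound.

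(b) Let $\Re p\ge0$ and $p\ne0$. Every nonzero entry of $L$ satisfies $|\widehat L_{\alpha\beta}(p)|<\widehat L_{\alpha\beta}(0)$, so $I-\widehat L(p)$ is invertible. By the Perron-Frobenius theorem, $(I-\widehat L(p))^{-1}$ has a simple pole at $0$ with residue $v\ell^\top$. Here $\ell$ is the positive left eigenvector of $\widehat L(0)$ with $\int u\,\ell^\top L(u)v\,\de u=1$. By the Riemann-Lebesgue lemma, there is no other pole in $\{\Re p\ge-c\}$ for small $c$.

The continuous function $G-L$ has Laplace transform $\widehat L^2(I-\widehat L)^{-1}$. By Plancherel's theorem, this is integrable on the lines $\Re p=\pm c$. Shift the inversion integral from $\Re p=c$ to $\Re p=-c$.
\end{proof}

\end{document}
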